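\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand\R{\mathbb R}
\newcommand\e{\varepsilon}
\newcommand\Id{\mathrm{Id}}
\newcommand\SO{\mathrm{SO}(3)}
\newcommand\G{\mathbf g}
\newcommand\II{\mathrm{II}}
\DeclareMathOperator\sym{sym}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\diag{diag}

\title{A homogenized bending theory for shells of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the $\Gamma$-limit of 3d nonlinear elasticity in the bending regime for composite shells and prestrained plates of arbitrary geometry. The material may vary across the thickness $h$ and oscillate along the surface with any period $\e\ll\sqrt h$. For a free shell the limit is a local bending energy. For a clamped shell it contains a second, non-local term, carried by tensile self-stresses. Both results rest on the fact that compression of order $h$ costs no energy in the limit, whatever the curvature.
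\end{abstract}

\section{Introduction}

In nonlinear bending theory, a thin body whose mid-surface $S$ carries a metric $g$ is described by an isometric immersion $u:S\to\R^3$,
\begin{equation}\label{iso}
\nabla u^T\nabla u=g,
\end{equation}
and its energy depends on the second fundamental form $\II$. For homogeneous materials this theory is a $\Gamma$-limit of 3d elasticity as the thickness $h$ tends to zero. See \cite{FJM} for plates, \cite{FJMM} for shells and \cite{LP} for non-Euclidean plates.

For composites and for prestrained bodies a second unknown appears. The deformed mid-surface has the metric $g+2hB$. The membrane strain $B$ leaves no trace in $u$, but it is coupled to the curvature in the energy
\begin{equation}\label{intro}
\int_S q(x',\II,B)\,dx'.
\end{equation}
To find the $\Gamma$-limit one has to decide which fields $B$ can accompany a given $u$. The usual way to produce $B$ is to replace $u$ by $u+hw$, where
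\begin{equation}\label{lin}
B=\sym(\nabla u^T\nabla w).
\end{equation}
Schmidt \cite{Sch} solved this equation on the non-affine part of smooth developable surfaces. Together with the density of such surfaces, this led Hornung, Neukamm and Vel\v ci\'c \cite{HNV} to the homogenized bending theory of plates; see \cite{Vel,BNPS} for extensions. Hornung and Vel\v ci\'c \cite{HV} treated convex shells, for which they proved that $u$ is smooth and \eqref{lin} is elliptic. For non-Euclidean plates with a prestrain of order $h$, Lewicka and Lu\v ci\'c \cite{LL} restrict the thickness average of the prestrain. Padilla-Garza \cite{PG} removes this restriction under geometric hypotheses, using wrinkles on flat regions. To our knowledge the general case has remained open, even for a shell made of two homogeneous layers. There \eqref{lin} changes type, $\II$ is only square integrable, and no density theorem is available. Moreover, every self-stress of the surface obstructs \eqref{lin}.

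In this article we solve the problem for all shells, with or without clamped edges. A strain $B$ occurs if and only if it respects the \emph{tensile} self-stresses (Proposition~\ref{P:strain}). A free shell has none, so every $B$ occurs. The resulting $\Gamma$-limit is given in Theorem~\ref{T:main}. The proof uses no regularity or structure theory for isometric immersions.

Section~\ref{S:setting} contains the setting and the main result. In Section~\ref{S:strain} we derive the conditions that a limiting strain must satisfy, and in Section~\ref{S:wrinkle} we show that they are sufficient. Section~\ref{S:proof} completes the proof.

\section{Setting and main result}\label{S:setting}

Let $S$ be a compact, connected, oriented surface with a possibly empty Lipschitz boundary and a smooth metric $g$. We cut $S$ into finitely many Lipschitz \emph{patches}, each with closure in an oriented chart. All formulas, including the measure $dx'$, are read in these charts. A planar domain is a single patch. Put
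\[
I=(-\tfrac12,\tfrac12),\quad \Omega=S\times I,\quad Y=[0,1)^2,\quad \G=\diag(g,1),\quad P=\G^{1/2}.
\]
For $x=(x',x_3)\in\Omega$ let $\nabla_h=(\partial_1,\partial_2,h^{-1}\partial_3)$. We write $\iota(A)=\diag(A,0)$ for a $2\times2$ matrix $A$, and $E'$ for the upper left $2\times2$ block of a $3\times3$ matrix $E$. The elastic energy of $u^h\in H^1(\Omega,\R^3)$ is
\begin{equation}\label{energy}
\mathcal E^h(u^h)=\int_\Omega W\Big(x,\frac{x'}\e,\nabla_hu^h\,(\Id-h\Pi^h)P^{-1}\Big)\,dx .
\end{equation}

\begin{assumption}\label{A:W}
The function $W(x,y,F)\in[0,\infty]$ is Borel and $Y$-periodic in $y$. For all arguments and all $R\in\SO$,
\begin{align}
&W(x,y,RF)=W(x,y,F),\tag{FI}\\
&W(x,y,F)\ge c\dist^2(F,\SO),\tag{ND}\\
&|W(x,y,\Id+G)-Q(x,y,G)|\le|G|^2r(|G|).\tag{QE}
\end{align}
Here $c>0$, $r(t)\in[0,\infty]$ tends to $0$ as $t\to0$, and $Q(x,y,\cdot)$ is a quadratic form with bounded coefficients. The prestrain satisfies $\Pi^h(x)-\Pi(x,x'/\e)\to0$ uniformly, where $\Pi$ is a bounded Borel matrix field, $Y$-periodic in $y$. On each patch, $Q$ and $\Pi$ are uniformly continuous in $x'$, uniformly in $(x_3,y)$.
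\end{assumption}

This covers prestrained plates, for which $g$ is any metric. It also covers a shell with mid-surface $\theta:S\to\R^3$. In that case $g=\nabla\theta^T\nabla\theta$ and $\Pi=x_3\,\iota(g^{-1}\II_\theta)$. The frame of $\theta$ and the area element are absorbed into $W$, and the remaining volume factor $1+O(h)$ does not affect the limit.

\begin{assumption}\label{A:gamma}
The period $\e=\e(h)$ satisfies $h/\e\to\gamma\in[0,\infty]$ and $\e^2/h\to0$ as $h\to0$.
\end{assumption}

The shell is clamped along a set $D\subset\partial S$, which is empty or a finite union of non-degenerate closed arcs. Let $u_0,v_0:S\to\R^3$ be smooth, with $\nabla u_0^T\nabla u_0=g$ at the points of $D$, and let $n_0$ be the normal of $u_0$ near $D$. We set $\mathcal E^h(u^h)=\infty$ unless $u^h\in H^1(\Omega,\R^3)$ and
\begin{equation}\label{bc}
u^h=u_0+h(v_0+x_3n_0)\qquad\text{on }D\times I .
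\end{equation}
The limiting deformations form the class
\[
\mathcal A=\{u\in H^2(S,\R^3):\ \eqref{iso}\text{ holds a.e., and }u=u_0,\ n=n_0\text{ on }D\}.
\]
Here $n$ is the oriented unit normal of $u$, and $\II=\nabla u^T\nabla n$. Functions on $S$ are regarded as functions on $\Omega$.

\begin{definition}[Relaxation formula]\label{D:relax}
Let $\mathcal V_\gamma$ be the closure in $L^2(I\times Y,\R^{3\times3}_{\sym})$ of the following fields, where all functions are smooth and periodic in $y$:
\begin{enumerate}[(a)]
\item $\sym(\nabla_y\phi,\gamma^{-1}\partial_3\phi)$ with $\phi(x_3,y)\in\R^3$, if $0<\gamma<\infty$;
\item $\sym(\nabla_y\phi,d)$ with $\phi(x_3,y)\in\R^3$ and $d(x_3)\in\R^3$, if $\gamma=\infty$;
\item $\iota(\sym\nabla_y\xi+x_3\nabla_y^2\omega)+\sym(d\otimes e_3)$ with $\xi(y)\in\R^2$, $\omega(y)\in\R$ and $d(x_3,y)\in\R^3$, if $\gamma=0$.
\end{enumerate}
With $q(x,y,E)=Q\big(x,y,P^{-1}(E-\sym(\G\Pi))P^{-1}\big)$, define for $A,B\in\R^{2\times2}_{\sym}$
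\[
q_\gamma(x',A,B)=\min_{V\in\mathcal V_\gamma}\iint_{I\times Y}q\big(x,y,\iota(B+x_3A)+V\big)\,dy\,dx_3 .
\]
\end{definition}

The fields $\iota(B)$, $\iota(x_3A)$ and $V$ are mutually orthogonal in $L^2(I\times Y)$, and $Q$ is uniformly positive on symmetric matrices. Hence $q_\gamma$ is a quadratic polynomial in $(A,B)$ with uniformly positive definite leading part.

\begin{definition}[Tensile self-stresses]
For $u\in\mathcal A$ put $e_u(w)=\sym(\nabla u^T\nabla w)$. Let $\mathcal T(u)$ be the cone of all positive semidefinite $\sigma\in L^2(S,\R^{2\times2}_{\sym})$ such that
\[
\int_S\sigma:e_u(w)\,dx'=0\qquad\text{for all }w\in H^1(S,\R^3)\text{ with }w=0\text{ on }D .
\]
The set of admissible membrane strains is
\[
\mathcal B(u)=\Big\{B\in L^2(S,\R^{2\times2}_{\sym}):\ \int_S\sigma:(B-e_u(v_0))\,dx'\ge0\text{ for all }\sigma\in\mathcal T(u)\Big\}.
\]
\end{definition}

The limiting functional is
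\[
\mathcal E_\gamma(u)=\min_{B\in\mathcal B(u)}\int_Sq_\gamma(x',\II,B)\,dx'\qquad\text{for }u\in\mathcal A,
\]
and $\mathcal E_\gamma(u)=\infty$ otherwise.

\begin{theorem}\label{T:main}
Let Assumptions \ref{A:W} and \ref{A:gamma} hold.
\begin{enumerate}[(i)]
\item (Lower bound). If $u^h\to u$ in $L^2(\Omega,\R^3)$, then
\[
\liminf_{h\to0}h^{-2}\mathcal E^h(u^h)\ge\mathcal E_\gamma(u).
\]
\item (Upper bound). For each $u\in\mathcal A$ there are $u^h\to u$ in $L^2(\Omega,\R^3)$ with
\[
\lim_{h\to0}h^{-2}\mathcal E^h(u^h)=\mathcal E_\gamma(u).
\]
\end{enumerate}
\end{theorem}

Sequences with $\mathcal E^h(u^h)\le Ch^2$ are precompact, up to translations if $D=\emptyset$ (Lemma~\ref{L:compact}). So the theorem yields convergence of minimizers in the usual way.

To display the structure of the limit, complete the square:
\[
q_\gamma(x',A,B)=\bar q_\gamma(x',A)+\mathbb C(x')\big(B-B_*(x',A)\big):\big(B-B_*(x',A)\big).
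\]
Here $\bar q_\gamma=\min_Bq_\gamma$, the tensor $\mathbb C$ is positive definite, and $B_*$ is affine in $A$.

\begin{corollary}\label{C}
For $u\in\mathcal A$,
\begin{multline}\label{dual}
\mathcal E_\gamma(u)=\int_S\bar q_\gamma(x',\II)\,dx'\\
+\max_{\sigma\in\mathcal T(u)}\int_S2\sigma:\big(e_u(v_0)-B_*(x',\II)\big)-\mathbb C^{-1}\sigma:\sigma\,dx'.
\end{multline}
The second term vanishes if $D=\emptyset$. It also vanishes, for any $D$ and $v_0$, if $g$ has positive Gauss curvature almost everywhere.
\end{corollary}

\begin{remarks}
\begin{enumerate}[(i)]
\item For a free flat plate without prestrain, with $W$ independent of $x$ and $\gamma>0$, we recover the theorem of \cite{HNV}. Their density $Q_{2,\gamma}$ is $\bar q_\gamma$.

\item The second term in \eqref{dual} is non-local, and it occurs already for plates. Let $S=[0,1]^2$, $g=\Id$, $D=\{x_2\in\{0,1\}\}$ and $u_0=(\sin x_1,x_2,\cos x_1)$. The lines $x_1=\mathrm{const}$ are taut, so $\mathcal A=\{u_0\}$. Testing with $w=\psi n$ gives $\sigma_{11}=0$, and one finds
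\[
\mathcal T(u_0)=\{\lambda(x_1)\,e_2\otimes e_2:\ \lambda\ge0\}.
\]
The second term is therefore
\[
\int_0^1\frac{\big(\int_0^1(\partial_2v_0\cdot e_2-(B_*)_{22})\,dx_2\big)_+^2}{\int_0^1(\mathbb C^{-1})_{2222}\,dx_2}\,dx_1 .
\]
The cylinder resists axial extension of order $h$, but offers no resistance to axial compression of this order. Similarly, a clamped shell of positive curvature does not feel $v_0$ at all. Linear shell theory predicts a membrane energy of order $h^2$ in both situations. These statements concern global minimizers and say nothing about metastable states.

\item We do not treat $h\lesssim\e^2$. The formula is known to change for plates with $h\ll\e^2$; see \cite{NO,CC}.
\end{enumerate}
\end{remarks}

We now describe the approach. By duality, every $B\in\mathcal B(u)$ is close to $e_u(w)+M$, where $M$ is positive semidefinite. The task is to store the excess length $hM$ in wrinkles. Ordinary wrinkles of slope $\sqrt h$ and wavelength $\lambda$ cost $h^3/\lambda^2$ in bending. Unless their crests follow an asymptotic direction, they also cost $h\lambda^2$ in stretching. The sum is at least of order $h^2$, so these wrinkles change the limit.

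We combine two observations. First, if the profile is an \emph{asymmetric} zigzag and the crests are suitably \emph{curved}, the leading stretching term cancels. This works at large slopes $s\sqrt h$, where an excess length $s^2h$ costs an arbitrarily small multiple of $s^2h^2$. Second, on a curved surface any two strains can be laminated by a linear displacement. The steep wrinkles can therefore be confined to a fraction $s^{-2}$ of the area.

Curved folds go back to Pogorelov \cite{Pog}, and herringbone patterns are used for shells on a substrate in \cite{Tob}. Hor\'ak, Lord and Peletier \cite{HLP} showed, with a Yoshimura pattern, that an infinite cylinder has states of negative total potential under any axial load. The one-sided constraint defining $\mathcal B(u)$ is akin to the relaxed F\"oppl theory of flat membranes \cite{CMM}.

\section{Limits of the nonlinear strain}\label{S:strain}

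Write $F^h=\nabla_hu^h$ and
\[
d^h=\dist(F^hP^{-1},\SO),\qquad E^h=\frac{(F^h)^TF^h-\G}{2h}.
\]
We say that $u^h$ has \emph{finite bending energy} if it satisfies \eqref{bc} and $\|d^h\|_{L^2}\le Ch$. By (ND), this holds whenever $\mathcal E^h(u^h)\le Ch^2$.

Let $\chi^h$ be the indicator function of $\{d^h\le\sqrt h\}$. Since $|E^h|\le C(d^h+(d^h)^2)/h$, finite bending energy implies
\begin{equation}\label{split}
\chi^hE^h\text{ is bounded in }L^2,\qquad (1-\chi^h)E^h\to0\text{ in }L^1 .
\end{equation}
The two-scale limit of $E^h$ means the weak two-scale limit of $\chi^hE^h$ on each patch, with fast variable $y=x'/\e$; see \cite{All,HNV}.

\begin{proposition}\label{P:strain}
Let $u\in\mathcal A$.
\begin{enumerate}[(a)]
\item If $u^h\to u$ in $L^2$ with finite bending energy, then every two-scale limit of a subsequence of $E^h$ has the form
\begin{equation}\label{form}
E=\iota(B+x_3\II)+V,\qquad B\in\mathcal B(u),\quad V\in L^2(S,\mathcal V_\gamma).
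\end{equation}
\item For every $E$ of this form there are $u^h\to u$ in $L^2$, satisfying \eqref{bc}, such that $d^h\to0$ uniformly and $E^h\to E$ strongly two-scale in $L^2$.
\end{enumerate}
\end{proposition}

For free plates, part (b) shows that the description in \cite[Proposition~3.2]{HNV} is exhaustive. The restriction on $B$ at affine $u$, asserted in the remarks following that proposition, is not present; compare \cite{PG}.

We use the following consequence of the rigidity estimate of \cite{FJM}, proved for general metrics in \cite{LP}. If $U$ is a Lipschitz coordinate domain and $\|d^h\|_{L^2(U\times I)}\le Ch$, then there are $R^h\in H^1(U,\R^{3\times3})$ with
\begin{equation}\label{rigid}
\|F^h-R^h\|_{L^2(U\times I)}\le Ch,\qquad\|R^h\|_{H^1(U)}\le C .
\end{equation}

\begin{lemma}\label{L:compact}
Let $u^h$ have finite bending energy, and mean zero if $D=\emptyset$. Along a subsequence, $u^h\to u\in\mathcal A$ and $F^h\to(\nabla u,n)$ strongly in $L^2$.
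\end{lemma}

\begin{proof}
The function $d^h$ does not depend on the chart, so we may apply \eqref{rigid} in overlapping charts. This gives the convergences, with $u\in H^2$ satisfying \eqref{iso} and $u=u_0$ on $D$. The moments
\[
\frac{12}h\int_Ix_3u^h\,dx_3=6\int_I(\tfrac14-x_3^2)F^he_3\,dx_3
\]
converge to $n$ in $L^2$. They are bounded in $H^1$ by \eqref{rigid}, and they equal $n_0$ on $D$. Hence $n=n_0$ on $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:strain}(a)]
\textbf{Step 1. The cell average.} By \eqref{split}, $E^h$ converges weakly in $L^1$ to $\bar E=\int_YE\,dy$. Let $\nabla'=(\partial_1,\partial_2)$. The quotient
\[
\frac{\nabla'u^h(x',x_3+t)-\nabla'u^h(x',x_3)}h=\nabla'\int_0^tF^h(x',x_3+\tau)e_3\,d\tau
\]
is bounded in $L^2$ by \eqref{rigid}, and so converges weakly to $t\nabla n$. Multiply it on the left by the transpose of $\frac12(\nabla'u^h(x',x_3+t)+\nabla'u^h(x',x_3))$, which converges strongly, and symmetrize. We obtain $\bar E'(x',x_3+t)-\bar E'(x',x_3)=t\,\II$. Thus $\bar E'=B+x_3\II$ for some $B\in L^2(S)$.

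\textbf{Step 2. The oscillating part.} Fix $k\in2\pi\mathbb Z^2\setminus\{0\}$ and put $\hat E=\int_YEe^{-ik\cdot y}dy$. For this step, rotate the coordinates so that $k=|k|e_1$. With $\partial_3^h=h^{-1}\partial_3$, the Saint-Venant operators
\begin{align*}
L_1E&=\partial_1^2E_{22}-2\partial_1\partial_2E_{12}+\partial_2^2E_{11},\\
L_2E&=\partial_1(\partial_3^hE_{12}-\partial_1E_{23})-\partial_2(\partial_3^hE_{11}-\partial_1E_{13}),\\
L_3E&=(\partial_3^h)^2E_{11}-2\partial_1\partial_3^hE_{13}+\partial_1^2E_{33}
\end{align*}
annihilate affine fields and all fields $\sym\nabla_hv$. Let $m=\min(h,\e)$ and $\rho=\max(h,\e)$, and let $L$ be one of $\e^2L_1$, $\e mL_2$, $m^2L_3$. Put $\Psi=\psi(x)e^{-i|k|x_1/\e}$, where $\psi$ is a test function on the product of a patch with $I$.

Take a partition of unity $\chi_j(x')$ at scale $\rho$, subordinate to squares $U_j$ of side comparable to $\rho$ with bounded overlap. The fields $L^*(\chi_j\Psi)$ are bounded uniformly in $j$ and $h$. Let $F_j$ be the mean of $R^h$ over $U_j$. On $U_j\times I$,
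\[
2hE^h=2\sym\nabla_h(F_j^Tu^h)-F_j^TF_j-\G+(F^h-F_j)^T(F^h-F_j),
\]
and $\G$ is affine up to $O(\rho^2)$. By \eqref{rigid} and Poincar\'e's inequality,
\[
\Big|\int E^h:L^*\Psi\,dx\Big|\le\frac Ch\sum_j\int_{U_j\times I}\big(|F^h-F_j|^2+\rho^2\big)\,dx\le C\frac{\rho^2}h\to0 .
\]
Put $\kappa=i|k|$, $\alpha=\lim m/\e$ and $\beta=\lim m/h$. In the limit we obtain
\begin{gather*}
\hat E_{22}=0,\qquad\beta\,\partial_3\hat E_{12}=\alpha\kappa\hat E_{23},\\
\beta^2\partial_3^2\hat E_{11}-2\alpha\beta\kappa\,\partial_3\hat E_{13}+\alpha^2\kappa^2\hat E_{33}=0 .
\end{gather*}

If $\gamma>0$, then $\beta/\alpha=\gamma^{-1}$. Define
\[
\phi_1=\hat E_{11}/\kappa,\qquad\phi_2=2\hat E_{12}/\kappa,\qquad\phi_3=(2\hat E_{13}-\gamma^{-1}\partial_3\phi_1)/\kappa .
\]
The three relations say that $\hat E=\sym(\kappa\phi,0,\gamma^{-1}\partial_3\phi)$. For finite $\gamma$ they also give $\phi\in H^1(I)$ for almost every $x'$.

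If $\gamma=0$, then $\alpha=0$ and $\beta=1$. The relations say that $\hat E_{22}=0$, that $\hat E_{12}$ is constant in $x_3$, and that $\hat E_{11}$ is affine in $x_3$.

In each case $\hat Ee^{ik\cdot y}$ belongs to the complexification of $\mathcal V_\gamma$ for almost every $x'$. The mean $\bar E-\iota(B+x_3\II)$ has entries only in the third row and column, so it lies in $\mathcal V_\gamma$ too. Summing the Fourier series gives $V\in L^2(S,\mathcal V_\gamma)$.

\textbf{Step 3. The tension inequality.} Let $\sigma\in\mathcal T(u)$. Write $\sigma=\sum_{i=1}^2\lambda_i\tau_i\otimes\tau_i$ with $0\le\lambda_i\in L^2$ and measurable $g$-unit vectors $\tau_i$. The functions $t_i^h=(|\nabla'u^h\tau_i|-1)/h$ are bounded in $L^2$, and
\[
(E^h)'\tau_i\cdot\tau_i=t_i^h+\tfrac h2(t_i^h)^2 .
\]
Hence $t_i^h\rightharpoonup(B+x_3\II)\tau_i\cdot\tau_i$ in $L^2$. Since $|\nabla u\,\tau_i|=1$, we have
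\[
h\,t_i^h\ge\nabla u\,\tau_i\cdot(\nabla'u^h-\nabla u)\tau_i .
\]
Let $\bar u^h=\int_Iu^h\,dx_3$. Then $\bar u^h-u-hv_0$ vanishes on $D$, and therefore
\[
\sum_i\int_\Omega\lambda_it_i^h\,dx\ge\frac1h\int_S\sigma:e_u(\bar u^h-u)\,dx'=\int_S\sigma:e_u(v_0)\,dx'.
\]
The left-hand side tends to $\int_S\sigma:B\,dx'$. Thus $B\in\mathcal B(u)$.
\end{proof}

\section{Compression at no cost}\label{S:wrinkle}

At the length scale $\sqrt h$, a surface with second fundamental form $A$ is governed by the shallow shell strain
\[
\mathcal S_A(\varphi,\zeta)=\sym\nabla\zeta+\varphi A+\tfrac12\nabla\varphi\otimes\nabla\varphi .
\]
We allow all smooth $\varphi:\R^2\to\R$ and $\zeta:\R^2\to\R^2$ that are bounded together with each of their derivatives. For bounded $f\ge0$ let
\[
\langle f\rangle=\limsup_{R\to\infty}\ \sup_{z\in\R^2}\fint_{z+(0,R)^2}f .
\]
This upper mean is subadditive and invariant under rotations. It is the usual mean when $f$ is periodic. For $A,M\in\R^{2\times2}_{\sym}$ define
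\[
w_A(M)=\inf_{\varphi,\zeta}\big\langle|\mathcal S_A(\varphi,\zeta)-M|^2+|\nabla^2\varphi|^2\big\rangle .
\]
Clearly $w_A(0)=0$, and $\sqrt{w_A}$ is $1$-Lipschitz. The next lemma is the core of the article.

\begin{lemma}\label{L:cell}
If $M$ is positive semidefinite, then $w_A(M)=0$ for every $A$.
\end{lemma}

\begin{proof}
\textbf{Step 1. The flat case.} Let $A=0$. Here two Nash corrugations suffice. We may assume $M=\diag(m_1,m_2)$. Put $\lambda_1=\lambda^2$, $\lambda_2=\lambda$, and
\begin{gather*}
\varphi_i(x_i)=\frac{2\sqrt{m_i}}{\lambda_i}\sin(\lambda_ix_i),\qquad\varphi=\varphi_1+\varphi_2,\\
\zeta=-\sum_i\frac{m_i}{2\lambda_i}\sin(2\lambda_ix_i)\,e_i-\varphi_1'\varphi_2\,e_1 .
\end{gather*}
Then $\mathcal S_0(\varphi,\zeta)-M=-\varphi_1''\varphi_2\,e_1\otimes e_1$. This and $\nabla^2\varphi$ are $O(\lambda)$, so we let $\lambda\to0$. From now on $A\ne0$.

\textbf{Step 2. The function $w_A$ is convex.} Choose orthonormal vectors $\tau,\nu$ with $A\tau\cdot\tau\neq0$. Given symmetric $M_0$ and $M_1$, there are $c\in\R$ and $b\in\R^2$ with
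\[
M_1-M_0=cA+\sym(b\otimes\nu).
\]
Let $(\varphi_i,\zeta_i)$ be competitors for $M_i$, and let $0<\theta<1$. Take a smooth $1$-periodic $\chi:\R\to[0,1]$ with mean $\theta$. We require that, in each period, $\chi$ equals $0$ or $1$ outside two intervals of total length $\delta$. Let $X'=\chi-\theta$ and $\chi_L=\chi(x\cdot\nu/L)$, and set
\begin{align*}
\varphi&=\chi_L\varphi_1+(1-\chi_L)\varphi_0-c(\chi_L-\theta),\\
\zeta&=\chi_L\zeta_1+(1-\chi_L)\zeta_0-LX(x\cdot\nu/L)\,b .
\end{align*}
Let $M_\theta=\theta M_1+(1-\theta)M_0$. On the strips where $\chi_L=i\in\{0,1\}$,
\[
\mathcal S_A(\varphi,\zeta)-M_\theta=\mathcal S_A(\varphi_i,\zeta_i)-M_i,\qquad\nabla^2\varphi=\nabla^2\varphi_i .
\]
On the other strips the integrand is at most $C+C_\delta/L$. Let $L\to\infty$ and then $\delta\to0$. This gives $w_A(M_\theta)\le\theta w_A(M_1)+(1-\theta)w_A(M_0)$.

By convexity and a rotation of coordinates, it remains to show that $w_A(t\,e_2\otimes e_2)=0$ for $t>0$. Write $A=a\,e_1\otimes e_1+\sym(b\otimes e_2)$ with $a\in\R$ and $b\in\R^2$.

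\textbf{Step 3. Steep wrinkles.} Let $f(y_1,y_2)$ be smooth and periodic in each variable. In Steps 3 and 4, subscripts on $f$ and $F$ denote derivatives, and a bar denotes the mean in the second variable. Suppose that
\begin{equation}\label{norm}
\bar f=0\quad\text{and}\quad\overline{f_2^2}=1\qquad\text{for all }y_1 .
\end{equation}
Put $N=\frac12\nabla f\otimes\nabla f+af\,e_1\otimes e_1$. A computation gives
\[
\partial_2^2N_{11}-2\partial_1\partial_2N_{12}+\partial_1^2N_{22}=af_{22}-\det\nabla^2f .
\]
The mean of this function in $y_2$ is $\partial_1^2\overline{N_{22}}=0$. So there is a unique periodic $H$ with
\begin{equation}\label{H}
\partial_2^2H=af_{22}-\det\nabla^2f,\qquad\bar H=0 .
\end{equation}
We claim that
\begin{equation}\label{key}
w_A(t\,e_2\otimes e_2)\le2t\,\langle H^2+f_{22}^2\rangle .
\end{equation}

Let $N_0$ be the mean of $N$ over a period cell. The periodic field $N-N_0-He_1\otimes e_1$ has mean zero and satisfies the planar compatibility condition. Hence there is a smooth periodic $Z$ with
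\[
\sym\nabla Z+N=N_0+He_1\otimes e_1 .
\]
Let $\tilde f$ be the periodic primitive of $f$ in $y_2$ with mean zero. For $s\ge1$ put $y=(x_1/\sqrt s,x_2)$ and $J=\diag(\sqrt s,s)$, and define
\[
\varphi(x)=sf(y),\qquad\zeta(x)=\big(s^{3/2}Z_1(y),\,s^2Z_2(y)\big)-s\tilde f(y)\,b .
\]
The last term cancels $\varphi\sym(b\otimes e_2)$ up to $O(\sqrt s)$. Thus
\begin{align*}
\mathcal S_A(\varphi,\zeta)&=J(\sym\nabla Z+N)J+O(\sqrt s)=JN_0J+sH\,e_1\otimes e_1+O(\sqrt s),\\
\nabla^2\varphi&=sf_{22}\,e_2\otimes e_2+O(\sqrt s).
\end{align*}
It follows that $w_A(JN_0J)\le s^2\langle H^2+f_{22}^2\rangle+O(s^{3/2})$. For $s^2\ge2t$, convexity and $w_A(0)=0$ give
\[
w_A(2ts^{-2}JN_0J)\le2t\langle H^2+f_{22}^2\rangle+O(s^{-1/2}).
\]
By \eqref{norm}, $2s^{-2}JN_0J\to e_2\otimes e_2$ as $s\to\infty$. This proves \eqref{key}.

\textbf{Step 4. Curved asymmetric crests.} We make the right-hand side of \eqref{key} arbitrarily small. Let $\delta$ be small and $\ell\ge1$. Consider the $\ell$-periodic step function equal to $2$ on one fifth of the period and to $-\frac12$ on the rest. It has mean $0$ and mean square $1$, and its values are the roots of $z^2-\frac32z-1$. Mollify it at scale $\delta$ and multiply by a normalizing factor $1+O(\delta/\ell)$. We obtain a smooth $\ell$-periodic $p$ with
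\begin{equation}\label{p}
\bar p=0,\qquad\overline{p^2}=1,\qquad\overline{(p')^2}\le\frac C{\delta\ell},\qquad\int_0^\ell\big|p^2-\tfrac32p-1\big|\le C\delta .
\end{equation}
Choose a smooth $\ell$-periodic $\tilde p$ with mean $0$ and mean square $1$ that is orthogonal to $p$. Given $\mu>0$, choose a smooth $1$-periodic $\vartheta$ with $\int_0^1\cos\vartheta=0$, which takes the values $0$ or $\pi$ outside a set of measure $\mu$ per period. Define $F(r,z)$ by $\bar F=0$ and
\[
F_z(r,z)=\cos\vartheta(r)\,p(z)+\sin\vartheta(r)\,\tilde p(z).
\]
For large $L$, let $\mathsf c$ be an $L$-periodic solution of $\mathsf c''(y_1)=\frac{4a}3\cos\vartheta(y_1/L)$. Put
\[
f(y_1,y_2)=F\big(y_1/L,\ y_2+\mathsf c(y_1)\big).
\]
Then \eqref{norm} holds. All terms containing $\mathsf c'$ cancel in the determinant, and
\[
\det\nabla^2f=\mathsf c''F_zF_{zz}+L^{-2}(F_{rr}F_{zz}-F_{rz}^2).
\]
By \eqref{H}, $H=H_0(y_1/L,y_2+\mathsf c(y_1))+O(L^{-2})$, where $\overline{H_0}=0$ and
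\[
\partial_zH_0=aF_z-\tfrac{2a}3\cos\vartheta\,(F_z^2-1).
\]
Where $\vartheta\in\{0,\pi\}$, the right-hand side is $\mp\frac{2a}3(p^2-\frac32p-1)$, so $|H_0|\le C|a|\delta$ by \eqref{p}. Elsewhere $H_0$ and $F_{zz}$ are bounded independently of $\mu$ and $L$. Therefore
\[
\langle H^2+f_{22}^2\rangle\le Ca^2\delta^2+\frac C{\delta\ell}+C_{\delta,\ell}\,\mu+C_{\delta,\ell,\mu}\,L^{-2}.
\]
Choose in turn $\delta$ small, $\ell$ large, $\mu$ small and $L$ large.
\end{proof}

To transfer these patterns to a rough surface, we first smooth it at the scale $h$.

\begin{lemma}\label{L:smooth}
For $u\in\mathcal A$ there are smooth maps $u_h$, equal to $u_0$ near $D$, such that
\begin{multline}\label{smooth}
\|u_h-u\|_{H^2}+h^{-1}\|u_h-u\|_{H^1}+h\|\nabla^3u_h\|_{L^2}\\
+h\|\nabla^2u_h\|_{L^\infty}+h^2\|\nabla^3u_h\|_{L^\infty}\to0 .
\end{multline}
The metrics $g_h=\nabla u_h^T\nabla u_h$ satisfy $g_h\to g$ uniformly and $\|g_h-g\|_{L^2}=o(h)$.
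\end{lemma}

\begin{proof}
On $D$, the frames $(\nabla u,n)$ and $(\nabla u_0,n_0)$ have the same Gram matrix and orientation. They agree on the tangent of $D$ and on $e_3$, so they coincide. Thus $u-u_0$ belongs to the space $X$ of maps $f\in H^2$ with $f=0$ and $\nabla f=0$ on $D$. Let $X_0\subset X$ consist of the smooth maps that vanish near $D$.

For $f\in X$ we construct $T_hf\in X_0$ as follows. By a partition of unity and Sobolev extension, we may work in the plane. Take a partition of unity $\chi_j$ subordinate to balls $B_j$ of radius $h$ with bounded overlap. By Poincar\'e's inequality there are affine maps $\ell_j$ with
\[
\|f-\ell_j\|_{L^2(3B_j)}+h\|\nabla(f-\ell_j)\|_{L^2(3B_j)}\le Ch^2\|\nabla^2f\|_{L^2(3B_j)} .
\]
If $2B_j$ meets $D$, we may take $\ell_j=0$, since $3B_j$ then contains an arc of $D$ of diameter at least $ch$. Put $T_hf=\sum\chi_j\ell_j$. Comparing neighbouring $\ell_j$ gives
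\[
|\nabla^kT_hf(x')|\le Ch^{1-k}\|\nabla^2f\|_{L^2(B(x',Ch))}\qquad(k=2,3).
\]
So the expression in \eqref{smooth}, formed with $f$ and $T_hf$ in place of $u$ and $u_h$, is at most $C\|f\|_{H^2}$.

In particular $T_hf\rightharpoonup f$ in $H^2$, and $X_0$ is dense in $X$ by Mazur's lemma. Write $u-u_0=f_1+f_2$ with $f_1\in X_0$ and $f_2$ small in $H^2$. The maps $u_0+f_1+T_hf_2$ and a diagonal argument give \eqref{smooth}.

Let $\delta_h$ be the distance of $\nabla u_h\,g^{-1/2}$ from the linear isometries of $\R^2$ into $\R^3$. By \eqref{smooth}, $\|\delta_h\|_{L^2}=o(h)$ and $h\|\nabla\delta_h\|_{L^\infty}\to0$. In two dimensions,
\[
\|\delta_h\|_{L^\infty}\le C\big(h^{-1}\|\delta_h\|_{L^2}+h\|\nabla\delta_h\|_{L^\infty}\big)\to0 .
\]
The claims on $g_h$ follow.
\end{proof}

\begin{proposition}\label{P:surface}
Let $u\in\mathcal A$ and $B\in\mathcal B(u)$. There are smooth immersions $v^h$, equal to $u_0+hv_0$ near $D$, whose metrics $g^h$ satisfy
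\begin{gather}
v^h\to u\ \text{ in }H^2,\qquad\frac{g^h-g}{2h}\to B\ \text{ in }L^2,\label{s1}\\
\|g^h-g\|_{L^\infty}+h\|\nabla^2v^h\|_{L^\infty}\to0 .\label{s2}
\end{gather}
\end{proposition}

\begin{proof}
By a diagonal argument it suffices, for each $\eta>0$, to obtain \eqref{s2} and to obtain \eqref{s1} up to errors whose squared norms have $\limsup$ at most $C\eta$.

\textbf{Step 1. Choice of the patterns.} Consider the convex cone of fields $e_u(w)+M$, where $w\in H^1$ vanishes on $D$ and $M\in L^2$ is positive semidefinite. Its dual cone is $\mathcal T(u)$. By the bipolar theorem its closure is $\mathcal B(u)-e_u(v_0)$. Hence there are a smooth $w$, equal to $v_0$ near $D$, and a field $M\ge0$ with
\[
\|B-e_u(w)-M\|_{L^2}^2\le\eta .
\]

Let $z$ be an $L^2$-Lebesgue point of $\II$ and $M$ in the interior of a patch. Lemma~\ref{L:cell} provides $(\varphi_z,\zeta_z)$ with
\[
\big\langle|\mathcal S_{\II(z)}(\varphi_z,\zeta_z)-M(z)|^2+|\nabla^2\varphi_z|^2\big\rangle\le\eta .
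\]
All sufficiently small squares $U$ centred at $z$ satisfy
\[
\fint_U\|\varphi_z\|_{L^\infty}^2|\II-\II(z)|^2+|M-M(z)|^2\,dx'\le\eta .
\]
By Vitali's theorem we can select finitely many disjoint squares $U_j$ of this kind, with patterns $(\varphi_j,\zeta_j)$, such that $\int|M|^2\le\eta$ over the rest of $S$. Finally choose $\chi_j\in C_c^\infty(U_j,[0,1])$, equal to $1$ outside a thin layer along $\partial U_j$.

\textbf{Step 2. The surfaces.} Let $u_h$ be as in Lemma~\ref{L:smooth}, and let $n_h$ be its normal. Define
\[
v^h=u_h+hw+\sum_j\chi_j\Big[h\,\varphi_j\Big(\frac{x'}{\sqrt h}\Big)n_h+h^{3/2}\,\nabla u_h\,g^{-1}\zeta_j\Big(\frac{x'}{\sqrt h}\Big)\Big].
\]
We drop the index $j$, evaluate the patterns and their derivatives at $x'/\sqrt h$, and put $K_h=1+|\nabla^2u_h|$. Then
\begin{align*}
\nabla v^h={}&\nabla u_h+\sqrt h\,\chi\,n_h\otimes\nabla\varphi\\
&+h\big[\nabla w+\varphi\,n_h\otimes\nabla\chi+\chi\varphi\nabla n_h+\chi\nabla u_h\,g^{-1}\nabla\zeta\big]+O(h^{3/2}K_h),\\
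\nabla^2v^h={}&\nabla^2u_h+\chi\,n_h\otimes\nabla^2\varphi+O\big(\sqrt hK_h+hK_h^2+h|\nabla^3u_h|\big).
\end{align*}
Together with Lemma~\ref{L:smooth}, these formulas give \eqref{s2}. The remainder in the second formula tends to zero in $L^2$. Hence $\limsup\|v^h-u\|_{H^2}^2\le C\eta$.

We have $\nabla u_h^Tn_h=0$, and $\nabla u_h^T\nabla n_h\to\II$ in $L^2$. Also $\sqrt hK_h+hK_h^2\to0$ in $L^2$. The first formula therefore yields
\[
\frac{g^h-g}{2h}=e_u(w)+\chi(\sym\nabla\zeta+\varphi\,\II)+\tfrac12\chi^2\,\nabla\varphi\otimes\nabla\varphi+o(1)\qquad\text{in }L^2 .
\]
On the part of $U_j$ where $\chi_j=1$, the terms containing $\chi$ add up to
\[
\mathcal S_{\II(z_j)}(\varphi_j,\zeta_j)+\varphi_j(\II-\II(z_j)),
\]
where $z_j$ is the centre of $U_j$. By Step 1, their squared $L^2$-distance from $M$ has $\limsup$ at most $C\eta|U_j|$. On the thin layer these terms are bounded by $C_j(1+|\II|)$, with $C_j$ independent of $\chi_j$. So the layers contribute at most $\eta$ if they are thin enough. This proves the claim.
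\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:strain}(b)]
By density and a diagonal argument, we may assume that $V$ is a finite sum of products $\psi(x')V_0(x_3,y)$. Here $\psi$ is smooth with compact support inside a patch, and $V_0$ is one of the fields listed in Definition~\ref{D:relax}. With $y=x'/\e$, we associate with such a product the displacement
\begin{align*}
&h\e\psi\phi&&\text{if }0<\gamma<\infty,\\
&h\e\psi\phi+h^2\psi\int_0^{x_3}d&&\text{if }\gamma=\infty,\\
&\big(h\e\psi\xi+hx_3\nabla'(\e^2\psi\omega),\,-\e^2\psi\omega\big)+h^2\psi\int_0^{x_3}d&&\text{if }\gamma=0 .
\end{align*}
Let $\Phi^h$ be the sum of these displacements. By Assumption~\ref{A:gamma}, uniformly on $\Omega$,
\begin{equation}\label{Phi}
h^{-1}\sym\nabla_h\Phi^h-V(x,x'/\e)\to0,\qquad\nabla_h\Phi^h=o(\sqrt h),\qquad\Phi^h=o(h).
\end{equation}

Take $v^h$ from Proposition~\ref{P:surface}. Let $\nu^h$ be its normal and $\mathbf R^h=(\nabla v^h,\nu^h)$. Put
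\[
u^h=v^h+hx_3\nu^h+\mathbf R^h\G^{-1}\Phi^h .
\]
Then
\[
F^h=\mathbf R^h+hx_3(\nabla\nu^h,0)+\mathbf R^h\G^{-1}\nabla_h\Phi^h+o(h)\,(1+|\nabla^2v^h|).
\]
By \eqref{s2} and \eqref{Phi}, $d^h\to0$ uniformly. Moreover $(\mathbf R^h)^T\mathbf R^h=\diag(g^h,1)$ equals $\G+O(h)$ in $L^2$, and $h|\nabla\nu^h|^2\to0$ in $L^2$. Expanding $(F^h)^TF^h$ gives
\[
E^h=\iota\Big(\frac{g^h-g}{2h}+x_3(\nabla v^h)^T\nabla\nu^h\Big)+\frac1h\sym\nabla_h\Phi^h+o(1)\qquad\text{in }L^2 .
\]
By \eqref{s1} and \eqref{Phi}, this converges strongly two-scale to \eqref{form}.

It remains to enforce \eqref{bc}. On $D$, the normal $\nu^h$ equals the normal $\tilde n^h$ of $u_0+hv_0$, and $\tilde n^h-n_0=O(h)$ in $C^1$ near $D$. Add $hx_3\tilde\chi^h(n_0-\tilde n^h)$ to $u^h$, where $\tilde\chi^h$ is a cut-off at distance $\sqrt h$ from $D$. This changes $F^h$ by $O(h)$ on a set of vanishing measure, and so does not affect the limits.
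\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

Polar decomposition, (FI) and (QE) give the following expansion. If $\delta_h\to0$, then uniformly on $\{d^h\le\delta_h\}$,
\begin{equation}\label{taylor}
\Big|h^{-2}W\Big(x,\frac{x'}\e,F^h(\Id-h\Pi^h)P^{-1}\Big)-q\Big(x,\frac{x'}\e,E^h\Big)\Big|\le o(1)\,(1+|E^h|^2).
\end{equation}
Indeed, the matrix $\tilde F$ appearing in $W$ satisfies
\[
\tilde F^T\tilde F=\Id+2hP^{-1}\big(E^h-\sym(\G\Pi)\big)P^{-1}+o(h)(1+|E^h|).
\]
We also use that the convex quadratic functional $\int_\Omega q(x,x'/\e,\cdot)\,dx$ is lower semicontinuous under weak two-scale convergence and continuous under strong two-scale convergence; see \cite{All,HNV}.

\begin{proof}[Proof of Theorem~\ref{T:main} (lower bound)]
We may pass to a subsequence that realizes the lower limit, and assume that this limit is finite. Then $u\in\mathcal A$ by Lemma~\ref{L:compact}. Along a further subsequence, $\chi^hE^h$ has a two-scale limit $E$, which has the form \eqref{form} by Proposition~\ref{P:strain}(a). We use $W\ge0$, \eqref{taylor} with $\delta_h=\sqrt h$, and the fact that $\chi^h\to1$ in measure. This gives
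\begin{align*}
\liminf_{h\to0}h^{-2}\mathcal E^h(u^h)&\ge\liminf_{h\to0}\int_\Omega q\Big(x,\frac{x'}\e,\chi^hE^h\Big)\,dx\\
&\ge\iint_{\Omega\times Y}q(x,y,E)\,dy\,dx\ge\int_Sq_\gamma(x',\II,B)\,dx'.
\end{align*}
Since $B\in\mathcal B(u)$, the last integral is at least $\mathcal E_\gamma(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} (upper bound)]
The set $\mathcal B(u)$ is non-empty, closed and convex. So the minimum defining $\mathcal E_\gamma(u)$ is attained at some $B$. Let $V(x')$ be the minimizer in Definition~\ref{D:relax} for the pair $(\II(x'),B(x'))$. It is measurable in $x'$ and has norm at most $C(1+|\II|+|B|)$, so $V\in L^2(S,\mathcal V_\gamma)$. Take $u^h$ from Proposition~\ref{P:strain}(b). Since $d^h\to0$ uniformly, \eqref{taylor} holds on all of $\Omega$. Therefore
\[
h^{-2}\mathcal E^h(u^h)\to\iint_{\Omega\times Y}q\big(x,y,\iota(B+x_3\II)+V\big)\,dy\,dx=\mathcal E_\gamma(u).\qedhere
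\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The difference $\mathcal E_\gamma(u)-\int_S\bar q_\gamma\,dx'$ is the squared distance, in the norm induced by $\mathbb C$, from $B_*-e_u(v_0)$ to the dual cone of $\mathcal T(u)$. Formula \eqref{dual} is the usual dual expression for the distance to a closed convex cone.

Let $\sigma\in\mathcal T(u)$. If $D=\emptyset$, test with $w=u$. This gives $\int_S\sigma:g\,dx'=0$, and hence $\sigma=0$. For general $D$, testing with $w=\psi n$ gives $\sigma:\II=0$ almost everywhere. The Gauss equation $\det\II=K_g\det g$ holds almost everywhere for $H^2$ isometric immersions \cite{HV}. Where $K_g>0$, the form $\II$ is therefore definite, and again $\sigma=0$.
\end{proof}

\begin{thebibliography}{FJMM}
\bibitem[All]{All} G. Allaire, Homogenization and two-scale convergence, \emph{SIAM J. Math. Anal.} 23 (1992).
\bibitem[BNPS]{BNPS} K. B\"ohnlein, S. Neukamm, D. Padilla-Garza, O. Sander, A homogenized bending theory for prestrained plates, \emph{J. Nonlinear Sci.} 33 (2023).
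\bibitem[CC]{CC} M. Cherdantsev, K. Cherednichenko, Bending of thin periodic plates, \emph{Calc. Var.} 54 (2015).
\bibitem[CMM]{CMM} S. Conti, F. Maggi, S. M\"uller, Rigorous derivation of F\"oppl's theory for clamped elastic membranes leads to relaxation, \emph{SIAM J. Math. Anal.} 38 (2006).
\bibitem[FJM]{FJM} G. Friesecke, R. D. James, S. M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, \emph{Comm. Pure Appl. Math.} 55 (2002).
\bibitem[FJMM]{FJMM} G. Friesecke, R. D. James, M. G. Mora, S. M\"uller, Derivation of nonlinear bending theory for shells from three-dimensional nonlinear elasticity by Gamma-convergence, \emph{C. R. Math.} 336 (2003).
\bibitem[HLP]{HLP} J. Hor\'ak, G. J. Lord, M. A. Peletier, Cylinder buckling: the mountain pass as an organizing center, \emph{SIAM J. Appl. Math.} 66 (2006).
\bibitem[HNV]{HNV} P. Hornung, S. Neukamm, I. Vel\v ci\'c, Derivation of a homogenized nonlinear plate theory from 3d elasticity, arXiv:1210.5461; \emph{Calc. Var.} 51 (2014).
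\bibitem[HV]{HV} P. Hornung, I. Vel\v ci\'c, Regularity of intrinsically convex $W^{2,2}$ surfaces and a derivation of a homogenized bending theory of convex shells, \emph{J. Math. Pures Appl.} 115 (2018).
\bibitem[LL]{LL} M. Lewicka, D. Lu\v ci\'c, Dimension reduction for thin films with transversally varying prestrain: oscillatory and nonoscillatory cases, \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem[LP]{LP} M. Lewicka, M. R. Pakzad, Scaling laws for non-Euclidean plates and the $W^{2,2}$ isometric immersions of Riemannian metrics, \emph{ESAIM Control Optim. Calc. Var.} 17 (2011).
\bibitem[NO]{NO} S. Neukamm, H. Olbermann, Homogenization of the nonlinear bending theory for plates, \emph{Calc. Var.} 53 (2015).
\bibitem[PG]{PG} D. Padilla-Garza, Dimension reduction through Gamma convergence for general prestrained thin elastic sheets, \emph{Calc. Var.} 61 (2022).
\bibitem[Pog]{Pog} A. V. Pogorelov, \emph{Bendings of Surfaces and Stability of Shells}, Amer. Math. Soc., 1988.
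\bibitem[Sch]{Sch} B. Schmidt, Plate theory for stressed heterogeneous multilayers of finite bending energy, \emph{J. Math. Pures Appl.} 88 (2007).
\bibitem[Tob]{Tob} I. Tobasco, Curvature-driven wrinkling of thin elastic shells, \emph{Arch. Ration. Mech. Anal.} 239 (2021).
\bibitem[Vel]{Vel} I. Vel\v ci\'c, On the derivation of homogenized bending plate model, \emph{Calc. Var.} 53 (2015).
\end{thebibliography}

\end{document}
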